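\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ad}{\dim_\textup{A}}
\newcommand{\hd}{\dim_\textup{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}

\title{Assouad dimension of projections and visibility \\ of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the Assouad dimension of every orthogonal projection of every self-similar set $F\subset\R^d$, allowing arbitrary rotations and overlaps. Only countably many values occur, and almost every projection onto a $k$-plane is either bi-Lipschitz on $F$ or has image of Assouad dimension $k$. For strongly separated planar sets we decide exactly when the second alternative has positive probability. For this we prove that a planar self-similar set of dimension greater than $1$ has a radial projection of positive length from \emph{every} point. As a consequence we close a gap left open by Peres, Simon and Solomyak: almost all projections of the four corner Cantor set with ratio $\lambda<1/4$ have positive Hausdorff measure in their dimension if and only if $\lambda\leq1/9$. The same method shows that the arithmetic product of two self-similar subsets of the line has positive length whenever their dimensions sum to more than $1$.
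\end{abstract}

\section{Projections of Self-similar Sets}

Write $G(k,d)$ for the Grassmannian of $k$-planes in $\R^d$, and use the same letter $\pi$ for a subspace and for the orthogonal projection onto it. By the theorems of Marstrand and Mattila, the Hausdorff dimension $\hd\pi F$ of the projection of a Borel set is almost surely constant; see the survey \cite{seventy}. For the Assouad dimension only a lower bound survives. Fraser and Orponen \cite{FO} and Fraser \cite{Fraser} showed that $\ad\pi F\geq\min\{k,\ad F\}$ almost surely. In the plane the exceptional set has dimension zero by work of Orponen \cite{Orponen}, and is countable by work of Wu \cite{Wu}. In the other direction, Fraser and K\"aenm\"aki \cite{FK} realised every upper semi-continuous function $G(1,2)\to[0,1]$ as $\pi\mapsto\ad\pi F$ for a compact set $F$. Almost sure constancy also fails for the Assouad spectrum \cite{FFK}.

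The sets in \cite{FK} are built for the purpose, but the phenomenon was discovered in self-similar sets. Fraser and Orponen \cite{FO} proved the following for a planar self-similar set $F$. If the rotation group is infinite, then $\ad\pi F=1$ for all $\pi$. If it is finite, then $\ad \pi F=\hd\pi F$ when $\pi F$ has positive Hausdorff measure in its dimension, and $\ad\pi F=1$ otherwise. They combined this with the work of Peres, Simon and Solomyak \cite{PSS}, who showed for planar self-similar sets without rotations that the Hausdorff measure vanishes for almost every projection which is not injective. This gave examples of non-constancy in every dimension between $\log_53$ and $1$.

The restriction on the dimension comes from the difficulty of deciding whether the non-injective projections have positive measure. This is a question about the radial projection of $F-F$ from the origin, and theorems about typical viewpoints say nothing about it. For the four corner Cantor set with ratio $\lambda$ the answer is negative for $\lambda<1/9$ and positive for $\lambda>1/6$, and the range in between was left open; see \cite{PSS} and \cite[Chapter 10]{MattilaF}. We address this, together with the higher dimensional problem: \emph{what is the function $\pi\mapsto\ad\pi F$ when $F$ is self-similar, and when is it almost surely constant?}

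We end this section with the definitions. Let $N_r(E)$ be the least number of balls of radius $r$ which cover $E$. The \emph{Assouad dimension} $\ad E$ is the infimum of those $s$ for which $N_r(E\cap B(x,R))\leq C(R/r)^s$ for some $C$, all $x$, and all $0<r<R$. A \emph{self-similar set} is a compact set $F\subset\R^d$, with at least two points, such that $F=\bigcup_iS_iF$ for finitely many maps
\[
S_i(x)\ =\ r_iO_ix+b_i,\qquad 0<r_i<1,\quad O_i\in O(d).
\]
It is \emph{strongly separated} if the union is disjoint. The ratios are \emph{commensurable} if all the numbers $\log r_i/\log r_j$ are rational. We write $\G$ for the closure of the group generated by the $O_i$, and $\G^0$ for its identity component, which is an open normal subgroup. For a word $w=i_1\cdots i_n$ let $S_w=S_{i_1}\circ\dots\circ S_{i_n}$, with linear part $A_w=r_wO_w$. The sets $S_wF$ are called \emph{cylinders}. Finally, for $0<\rho<1$ let
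\[
\W(\rho)\ =\ \{i_1\cdots i_n\ :\ r_{i_1\cdots i_n}\leq\rho<r_{i_1\cdots i_{n-1}}\}.
\]

\section{Results}

Throughout, $1\leq k<d$. Given a subspace $\pi$, let $\hat\pi$ be the smallest $\G^0$-invariant subspace containing it. We call $\pi$ \emph{separated} if
\[
\#\{\hat\pi S_w|_F\ :\ w\in\W(\rho),\ \pi S_wF\cap B(x,\rho)\neq\emptyset\}
\]
is bounded independently of $x$ and $\rho$. The zero subspace is always separated. When $\G$ is finite we have $\hat\pi=\pi$, and this is the weak separation property for the projected system. Our first result describes every projection.

\begin{thm}\label{every}
For every self-similar set $F\subset\R^d$ and every $\pi\in G(k,d)$,
\[
\ad\pi F\ =\ \min\{k-\dim\pi'+\hd\pi'F\ :\ \pi'\subseteq\pi\text{ is separated}\}.
\]
Moreover, the function $\pi\mapsto\ad\pi F$ takes at most countably many values.
\end{thm}

When there are no rotations $\pi F$ is itself self-similar, and such a formula follows from the work of Garc\'ia \cite{Garcia}, which builds on that of Fraser, Henderson, Olson and Robinson \cite{FHOR}. The new difficulty is an infinite rotation group, which was treated in the plane in \cite{FO}.

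For typical projections all the intermediate values disappear. Let $\Sigma_k(F)$ be the set of $\pi\in G(k,d)$ which are \emph{not} bi-Lipschitz on $F$. This set is compact, and $\ad\pi F=\ad F$ outside it.

\begin{thm}\label{typical}
For every self-similar set $F\subset\R^d$ we have $\ad\pi F=k$ for almost every $\pi\in\Sigma_k(F)$. In particular, $\ad\pi F\in\{\ad F,k\}$ for almost every $\pi\in G(k,d)$.
\end{thm}

Thus at most two values occur with positive measure, whereas for compact sets any countable collection of values can do so \cite{FK}. It remains to find the size of $\Sigma_k(F)$.

\begin{thm}\label{threshold}
Let $F\subset\R^d$ be a strongly separated self-similar set with $\G$ finite, and suppose that $d=2$ or that the ratios are commensurable. Then $\Sigma_k(F)$ has positive measure if and only if
\[
\hd(F-F)\ >\ k.
\]
If $d=2$ and the ratios are not commensurable, this holds if and only if $\hd F>1/2$ and $F$ is not contained in a line.
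\end{thm}

The main ingredient is a radial projection theorem with no exceptional viewpoints. Let $P_a(x)=(x-a)/|x-a|$.

\begin{thm}\label{visible}
\textup{(i)} Let $K\subset\R^d$ be a self-similar set with $\hd K>d-1$ whose group $\G$ has an abelian subgroup of finite index, as is always the case when $d=2$. Then
\[
\HH^{d-1}\big(P_a(K\setminus\{a\})\big)\ >\ 0\qquad\text{for every }a\in\R^d.
\]

\textup{(ii)} Let $A,B\subset\R$ be self-similar sets with $\hd A+\hd B>1$. Then $A\cdot B$ and $A/(B\setminus\{0\})$ have positive Lebesgue measure.
\end{thm}

No separation condition is assumed here. The threshold in (i) is sharp: Simon and Solomyak \cite{SS} proved that a purely unrectifiable planar self-similar set of dimension $1$ satisfying the open set condition has null radial projections from every point. Statements of the type (i) and (ii) have been conjectured, and proved under stronger assumptions, by Yu \cite{Yu} and by Banaji and Yu \cite{BY}. For example, positive measure of $A\cdot B$ is obtained in \cite{BY} when both dimensions exceed $0.765\ldots$. For the dimension of nonlinear images see \cite{HS}, and for absolute continuity of orthogonal projections see \cite{ShSo,JS}.

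We now give three corollaries. The first extends the theorem of Fraser and Orponen on dense rotations to all dimensions.

\begin{cor}\label{transitive}
If $F$ is self-similar and $\G$ acts transitively on $G(k,d)$, then $\ad\pi F=k$ for every $\pi\in G(k,d)$.
\end{cor}

\begin{proof}
By Lemma \ref{invariance} below, the non-empty set $\Sigma_k(F)$ is all of $G(k,d)$ and $\ad\pi F$ does not depend on $\pi$. Now apply Theorem \ref{typical}.
\end{proof}

Fraser and Orponen \cite[Question 2.6]{FO} asked whether non-constancy can occur below dimension $\log_53$. For compact sets there is no obstruction \cite{FK}. Within the class where the question arose there is a sharp threshold.

\begin{cor}\label{half}
There is a strongly separated self-similar set $F\subset\R^2$ of dimension $s$ for which $\ad\pi F$ is not almost surely constant if and only if $1/2<s<1$.
\end{cor}

\begin{proof}
If $s\geq1$ or $\G$ is infinite, then $\ad\pi F=1$ almost surely, by Marstrand's theorem or Corollary \ref{transitive}. If $\G$ is finite and $s\leq1/2$, then $\hd(F-F)\leq2s\leq1$ and $\Sigma_1(F)$ is null. Given $1/2<s<1$, choose incommensurable ratios with $r_1^s+r_2^s+r_3^s=1$. As $r_1+r_2+r_3<1$, there are homotheties with these ratios and non-collinear fixed points which send the unit square to subsquares with disjoint projections to the horizontal axis. This projection is bi-Lipschitz on the attractor $F$, so $\ad\pi F=s$ on a non-empty open set. By Theorems \ref{typical} and \ref{threshold}, $\ad\pi F=1$ on a set of positive measure.
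\end{proof}

Finally, we settle the case of the four corner Cantor set. Let $C_\lambda$ be the attractor of $x\mapsto\lambda x$ and $x\mapsto\lambda x+1-\lambda$.

\begin{cor}\label{corner}
Let $0<\lambda<1/4$, $F=C_\lambda\times C_\lambda$ and $s=\log4/\log(1/\lambda)$. Then the following are equivalent: \textup{(a)} $\lambda\leq1/9$; \textup{(b)} $\HH^s(\pi F)>0$ for almost every $\pi$; \textup{(c)} $\ad\pi F$ is almost surely constant.
\end{cor}

\begin{proof}
The set $F-F$ is strongly separated, with nine maps of ratio $\lambda$. If $\lambda\leq1/9$, then almost every projection is bi-Lipschitz on $F$ by Theorem \ref{threshold}, giving (b) and (c). If $\lambda>1/9$, then $\ad\pi F=1$ with positive probability. For such $\pi$ we have $\HH^s(\pi F)=0$ by the theorem from \cite{FO} quoted above, so (b) fails. The map $(x,y)\mapsto x+2y$ separates the four first level squares, so $\ad\pi F=s$ on a non-empty open set, and (c) fails too.
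\end{proof}

\section{Matching cylinders and proofs of the theorems}

We write $X\lesssim Y$ if $X\leq CY$ for a constant $C$ which does not depend on the scales and points involved, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Except in Section \ref{secvisible}, we normalise so that $0\in F$ and $F$ has diameter $1$. Let $r_{\min}=\min_ir_i$.

\subsection{Some preliminaries: words, subsystems and limits}

An \emph{extension} of a word $u$ is a word which begins with $u$. Arguments of the following kind appear in \cite{Farkas}.

\begin{lma}\label{match}
Let $\eta>0$.
\begin{enumerate}
\item[\textup{(i)}] There is a finite set of words such that, for each $O\in\G$, one of them satisfies $\|OO_u-I\|<\eta$.
\item[\textup{(ii)}] Any finitely many words have extensions with a common ratio, which may be taken arbitrarily small, and with orthogonal parts within $\eta$ of $I$.
\item[\textup{(iii)}] There is $c>0$ such that, for all $\rho$, any $u,u'\in\W(\rho)$ have extensions $w,w'$ with
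\[
r_w\geq c\rho,\qquad\|r_w^{-1}A_w-I\|<\eta,\qquad\|r_w^{-1}A_{w'}-I\|<\eta.
\]
\end{enumerate}
\end{lma}

\begin{proof}
A closed subsemigroup of a compact group is a group, so the $O_u$ are dense in $\G$. This gives (i). For (ii), given $l$ words, first extend each so that its ratio is small and its orthogonal part is within $\eta/l$ of $I$. Then append to each of the new words all the others.

For (iii), apply (ii) to $u,u'$ with $\eta/2$. The resulting pair of suffixes gives the two norm inequalities for every pair of words whose triple $(r_{u'}/r_u,O_u,O_{u'})$ is close to the given one, where the required closeness depends only on $\eta$ and $r_{\min}$. These triples lie in the compact set $[r_{\min},r_{\min}^{-1}]\times\G^2$, so finitely many pairs of suffixes suffice.
\end{proof}

Call a self-similar set \emph{homogeneous} if its defining maps share the same linear part. The next lemma is essentially due to Peres and Shmerkin \cite{PS}.

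\begin{lma}\label{subsystem}
Suppose that $\G$ has an abelian subgroup of finite index, and let $0<s<\hd F$. Then there are finitely many words, with a common linear part and disjoint cylinders, whose maps have an attractor of dimension greater than $s$.
\end{lma}

\begin{proof}
Fix $s<s'<\hd F$. For small $\rho$ there are at least $\rho^{-s'}$ words in $\W(\rho)$ with disjoint cylinders. Their lengths are $O(\log(1/\rho))$, and the group generated by the $A_i$ has polynomial growth. Hence at least $\rho^{-s'}(\log(1/\rho))^{-C}$ of them have the same linear part, which is enough.
\end{proof}

We will use the weak tangent principle in the following form: if similar copies of compact subsets of $X$ converge to $Y$ in the Hausdorff metric, then $\ad Y\leq\ad X$; see \cite[Proposition 6.1.5]{MT}.

\begin{lma}\label{invariance}
For $O\in\G$ we have $\ad\pi OF=\ad\pi F$, and $\pi O$ is bi-Lipschitz on $F$ if and only if $\pi$ is.
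\end{lma}

\begin{proof}
The set $\pi O_wF$ is similar to a subset of $\pi F$, and a lower Lipschitz bound for $\pi$ on $F$ also holds for $\pi O_w$. Letting $O_w\to O$ gives one direction of each statement. The same argument applied to $\pi O$ and $O^{-1}$ gives the other.
\end{proof}

\subsection{Proof of Theorem \ref{every}}

We first treat separated subspaces.

\begin{lma}\label{sep}
If $\pi$ is separated, then $\ad\pi F=\hd\pi F$. Only countably many numbers arise in this way.
\end{lma}

\begin{proof}
Let $n(\rho)=N_\rho(\hat\pi F)$. We claim that $N_\rho(\hat\pi OF)\asymp n(\rho)$ uniformly in $O\in\G$. Choose words $u,u'$ of bounded length with $O\in\G^0O_u$ and $OO_{u'}\in\G^0$. Since $\hat\pi$ commutes with $\G^0$, the set $\hat\pi OF$ is similar to $\hat\pi S_uF\subseteq\hat\pi F$, and it contains the similar copy $\hat\pi OS_{u'}F$ of $\hat\pi F$. This proves the claim. Consequently,
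\begin{equation}\label{pieces}
N_{\rho\rho'}(\hat\pi S_wF)\ \asymp\ n(\rho')\qquad\text{for }w\in\W(\rho),\ 0<\rho'\leq1.
\end{equation}
If $B$ is a ball of radius $\rho$, then $\hat\pi(F\cap\pi^{-1}B)$ is covered by boundedly many of the sets in \eqref{pieces}. Therefore
\begin{equation}\label{local}
N_\rho(\pi F)\ \asymp\ n(\rho)\qquad\text{and}\qquad N_{\rho\rho'}(\pi F\cap B)\ \lesssim\ n(\rho').
\end{equation}
These give $n(\rho\rho')\lesssim n(\rho)n(\rho')$. The reverse inequality holds because each ball of radius $\rho$ centred in $\hat\pi F$ contains one of the sets in \eqref{pieces}. Hence $n(\rho)\asymp\rho^{-\alpha}$ for some $\alpha$, and \eqref{local} gives $\ad\pi F\leq\alpha$. If finitely many balls of radii $\rho_i<1$ cover $\pi F$, then \eqref{local} also gives $\delta^{-\alpha}\lesssim\sum_i(\rho_i/\delta)^\alpha$ for small $\delta$. Thus $\HH^\alpha(\pi F)>0$, and both dimensions equal $\alpha$.

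The number of distinct maps $\hat\pi S_w|_F$ with $w\in\W(\rho)$ is comparable to $N_\rho(\pi F)$. So $\alpha$ is determined by the set of pairs $(w,w')$ for which $V_{w,w'}=\operatorname{span}(S_w-S_{w'})(F)$ lies in $\hat\pi^\perp$. This set of pairs is determined by the sum of the corresponding spaces $V_{w,w'}$. That sum is already the sum of finitely many of them, so there are only countably many possibilities.
\end{proof}

\begin{lma}\label{nonsep}
If $\pi$ is not separated, then there is a subspace $\pi'\subset\pi$ of codimension one with $\ad\pi F\geq1+\ad\pi'F$.
\end{lma}

\begin{proof}
We stack near-coincidences of cylinders, as in \cite{FHOR,Garcia}. When $\G$ is infinite the scale and the orientation of a cylinder cannot be prescribed independently. We get around this by using rotations to vary the size of a near-coincidence continuously.

For an affine map $\Delta$ write $\|\Delta\|_F=\max_F|\Delta|$. By equivalence of norms there is $C_0$ such that every $\Delta$ is $C_0\|\Delta\|_F$-Lipschitz on $F$. Hence there are finitely many \emph{test words} $a_j$ such that, for every $\Delta$, we have $|\Delta|\geq\|\Delta\|_F/2$ on some $S_{a_j}F$. Extending the test words preserves this property. We also note that, for every neighbourhood $\mathcal N$ of $I$ in $\G^0$,
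\begin{equation}\label{orbit}
\sup_{O\in\mathcal N}|\pi Oy|\ \geq\ c(\mathcal N)\,|y|\qquad(y\in\hat\pi)
\end{equation}
with $c(\mathcal N)>0$. Indeed, if $\pi Oy$ vanishes on $\mathcal N$, then it vanishes on $\G^0$ by analyticity, so $y\perp\hat\pi$. Thus the left side is a norm on $\hat\pi$.

The maps $\rho^{-1}(\pi S_w-x)$ which occur in the definition of separation lie in a bounded subset of a finite dimensional space. By the pigeonhole principle there are words $w_n,w_n'$ such that
\[
\Delta_n\ =\ r_{w_n}^{-1}\hat\pi(S_{w_n'}-S_{w_n})\qquad\text{satisfies}\qquad\|\Delta_n\|_F>0,\quad\|\pi\Delta_n\|_F\to0.
\]
Appending a common word of bounded length, we may assume $O_{w_n}\in\G^0$. This keeps $\|\Delta_n\|_F$ positive, since every cylinder has the same affine hull as $F$. After passing to a subsequence, either $\|\Delta_n\|_F\to0$, in which case we put $p=\hat\pi$, or $\inf_n\|\Delta_n\|_F>0$, in which case we put $p=\pi$.

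By Lemma \ref{match}(i) there is $c_1\in(0,1/2)$ such that each interval $[c_1t,t]\subset(0,1]$ contains the ratio of a word with orthogonal part in $\G^0$. An \emph{$(N,\eps)$-cube} consists of words $z_\omega$ indexed by $\omega\in\{0,1\}^N$, a number $0<\rho\leq\eps r_{z_0}$, and vectors $v_1,\dots,v_N\in p$ with $c_1/2\leq|v_i|\leq1$, such that
\begin{equation}\label{cube}
\Big\|p(S_{z_\omega}-S_{z_0})-\rho\sum_i\omega_iv_i\Big\|_F\ <\ \eps\rho\qquad\text{for all }\omega.
\end{equation}
Cubes with $N=0$ exist trivially. We show that an $(N,\eps)$-cube yields an $(N+1,2\eps)$-cube, so that cubes exist for all $N$ and $\eps$.

It suffices to find $n$ and words $z,u$, with $O_z\in\G^0$, such that the following hold, where we drop the index $n$:
\begin{enumerate}
\item[(a)] \eqref{cube} remains true with $pO_{zwu}$ in place of $p$, possibly after rotating the vectors $v_i$;
\item[(b)] $c_1r_u\rho\leq\|pO_z\Delta\|_F\leq r_u\rho$ and $C_0r_u\leq\eps$;
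\item[(c)] $|pO_z\Delta|\geq\|pO_z\Delta\|_F/2$ on $S_uF$.
\end{enumerate}
Indeed, (b) and (c) say that on $S_uF$ the map $pO_z\Delta$ is within $\eps r_u\rho$ of a constant $r_u\rho v_{N+1}$, where $c_1/2\leq|v_{N+1}|\leq1$. Moreover,
\begin{align*}
p(S_{zwuz_\omega}-S_{zwuz_0})\ &=\ r_{zwu}\,pO_{zwu}(S_{z_\omega}-S_{z_0}),\\
p(S_{zw'uz_\omega}-S_{zwuz_\omega})\ &=\ r_{zw}\,pO_z\Delta\circ S_{uz_\omega}.
\end{align*}
So the words $zwuz_\omega$ and $zw'uz_\omega$, with the number $r_{zwu}\rho$, form the required cube. We will take $u=a_ju'$, where the test words have been extended to have a common ratio. Then (a) and (b) will hold for every $j$, and we choose $j$ last to obtain (c).

Suppose that $\|\Delta_n\|_F\to0$. Let $z$ be empty and arrange that $O_{a_j}\in\G^0$. For large $n$, the definition of $c_1$ provides $u'$ with $O_{u'}\in\G^0$ for which (b) holds. Condition (a) holds because $\hat\pi$ commutes with $\G^0$.

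Suppose instead that $\inf_n\|\Delta_n\|_F>0$. Choose $\eta>0$ such that \eqref{cube} holds with $\pi O$ in place of $\pi$ whenever $\|O-I\|<3\eta$. Let $\mathcal N\subseteq\G^0$ be a connected open neighbourhood of $I$ lying within $\eta$ of $I$. By \eqref{orbit} there is $c_2>0$ with $\sup_{O\in\mathcal N}\|\pi O\Delta_n\|_F>c_2$ for all $n$. Extend the test words so that $\|O_{a_j}-I\|<\eta$ and their common ratio is less than $\min\{\eps/C_0,c_2/\rho\}$. Take $u'$ from the finite set in Lemma \ref{match}(i) with $\|O_wO_{u'}-I\|<\eta$. Then $r_u$ is bounded below independently of $n$, so for large $n$
\[
\|\pi\Delta\|_F\ <\ r_u\rho/2\ <\ r_u\rho\ <\ \sup_{O\in\mathcal N}\|\pi O\Delta\|_F.
\]
By connectedness, $r_u\rho/2<\|\pi O\Delta\|_F<r_u\rho$ on a non-empty open subset of $\mathcal N$. Choosing $z$ with $O_z$ in this subset gives (a) and (b).

We now turn cubes into progressions. Fix $N$, and take a cube with $\eps=1/N$ and so many vectors that $N$ of them lie within $1/N$ of one of them, say $v$. Switching on these coordinates one at a time gives words $z_0,\dots,z_N$ and $\rho\leq r_{z_0}/N$ with
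\[
\|p(S_{z_j}-S_{z_0})-j\rho v\|_F\ \leq\ 2\rho\qquad(0\leq j\leq N).
\]
If $p=\hat\pi$, prefix all these words by a word $z$ with $O_z\in\G^0$ and $|\pi O_zv|\gtrsim1$, which exists by \eqref{orbit}. So in both cases we may assume that the last display holds with $p=\pi$ and $|v|\asymp1$. Appending a common suffix, we may also assume that $r_{z_0}\asymp N\rho$. Now translate the sets $\bigcup_j\pi S_{z_j}F$, scale them by $1/r_{z_0}$, and let $N\to\infty$ along a subsequence. The limit is
\[
Y\ =\ \pi OF+[0,1]v_*
\]
for some $O\in\G$ and non-zero $v_*\in\pi$, and $\ad\pi F\geq\ad Y$.

Let $\pi'=\pi\cap v_*^\perp$, and split $\pi OF$ into finitely many pieces $X$ of diameter at most $|v_*|/2$. For each piece, $Y$ contains the product of $\pi'X$ with an interval. By finite stability and Lemma \ref{invariance}, $\ad Y\geq1+\ad\pi'OF=1+\ad\pi'F$.
\end{proof}

If $\pi'\subseteq\pi$ is separated, then $\pi F\subseteq\pi'F\times\R^{k-\dim\pi'}$, and Lemma \ref{sep} gives $\ad\pi F\leq k-\dim\pi'+\hd\pi'F$. Applying Lemma \ref{nonsep} repeatedly leads to a separated subspace for which the reverse inequality holds. The countability statement now follows from Lemma \ref{sep}. \hfill\qed

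\subsection{Proof of Theorem \ref{typical}}

We adapt the density argument of \cite{PSS} so that it produces prescribed patterns. Both membership of $\Sigma_k(F)$ and the value of $\ad\pi F$ depend only on the kernel of $\pi$. We may therefore work with Lebesgue measure on the space of linear maps $\pi\colon\R^d\to\R^k$, and we let $\Sigma$ be the set of those which are not bi-Lipschitz on $F$.

For a finite set $P\subset\R^k$ let $U(P,\eps)$ be the open set of $\pi$ for which there are $b\in\R^k$, $\rho>0$ and points $x_p\in F$ with
\begin{equation}\label{pattern}
|\pi x_p-b-\rho p|\ <\ \eps\rho\qquad(p\in P).
\end{equation}
We claim that, for any $v\in\R^k$, almost every $\pi\in\Sigma\cap U(P,\eps)$ belongs to $U'=U(P\cup(P+v),2\eps)$. Granting this, and starting from $P=\{0\}$, almost every $\pi\in\Sigma$ belongs to $U(\{0,\dots,2^n-1\}^k,1/4)$ for all $n$. This implies $\ad\pi F=k$.

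Fix $\pi\in\Sigma\cap U(P,\eps)$ and the data in \eqref{pattern}. Choose $\eta>0$ such that \eqref{pattern} holds for $\pi'A$ whenever $\|\pi'-\pi\|<\eta$ and $\|A-I\|<\eta$. Let $t>0$ be small. The constants below do not depend on $t$. Since $\pi\in\Sigma$, there are $x,x'\in F$ with $\ell=|x'-x|>0$ and $|\pi(x'-x)|\leq t\ell$. Take words in $\W(t\ell)$ whose cylinders contain $x$ and $x'$, and let $w,w'$ be the extensions given by Lemma \ref{match}(iii). Then $y=S_{w'}(0)-S_w(0)$ is within $2t\ell$ of $x'-x$, so
\[
r_w\asymp t\ell,\qquad|y|\asymp\ell,\qquad|\pi y|\lesssim t\ell.
\]
Hence there is $\pi_0$ with $\pi_0y=r_w\rho v$ and $\|\pi_0-\pi\|\lesssim t$. Every $\pi'$ in a ball of radius comparable to $t$ around $\pi_0$ satisfies
\[
|\pi'y-r_w\rho v|\ <\ \eps r_w\rho.
\]
Put $b'=\pi'S_w(0)+r_wb$. By the choice of $\eta$, the point $\pi'S_w(x_p)$ is within $\eps r_w\rho$ of $b'+r_w\rho p$, and $\pi'S_{w'}(x_p)$ is within $2\eps r_w\rho$ of $b'+r_w\rho(p+v)$. Thus the whole ball lies in $U'$. As $t$ was arbitrary, $\pi$ is not a density point of the complement of $U'$. The claim follows from the Lebesgue density theorem. \hfill\qed

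\subsection{Proof of Theorem \ref{visible}}\label{secvisible}

On a small cylinder the radial projection is close to a linear projection, whose direction is the value of the radial projection itself. Lower bounds for the image measure can therefore be fed into an exceptional set estimate, and they come back improved. Linearising on small pieces is a standard device \cite{PSS,HS}; it is the iteration of this feedback which gives the sharp threshold.

Put $m=d-1$ and write $x=(x',x_d)\in\R^m\times\R$. For $x_d>0$ and $\theta\in\R^m$ let
\[
g(x)=x'/x_d,\qquad L_\theta y=y'-\theta y_d,\qquad\text{so that}\qquad Dg(x)=x_d^{-1}L_{g(x)}.
\]
We write $f\mu$ for the image of a measure $\mu$ under a map $f$. The following estimate is a version of the one behind Falconer's exceptional set theorem \cite{Falconer}.

\begin{lma}\label{fourier}
Let $\mu$ and $\sigma$ be measures of mass at most $1$, supported in fixed balls of $\R^d$ and $\R^m$, and let $R\geq1$. Suppose that $\mu(B(x,\rho))\lesssim\rho^s$ for all $x,\rho$, and that $\sigma(B(\theta,1/R))\lesssim R^{-\tau}$ for all $\theta$. Then
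\[
\int\!\!\int_{R/2\leq|\xi|\leq R}|\widehat{L_\theta\mu}(\xi)|^2\,d\xi\,d\sigma(\theta)\ \lesssim\ R^{2m-s-\tau}.
\]
\end{lma}

\begin{proof}
The integral equals $\int|\hat\mu|^2d\Lambda$, where $\Lambda$ is the image of $d\xi\,d\sigma$ under $(\xi,\theta)\mapsto(\xi,-\theta\cdot\xi)$. This measure is supported in a ball of radius $O(R)$. If the image point lies in a given unit ball, then $\xi$ lies in a unit ball and, given $\xi$, the point $\theta$ lies in a slab of width $O(1/R)$. So unit balls have $\Lambda$-measure $O(R^{m-1-\tau})$. If $\chi$ is a smooth cutoff equal to $1$ on the support of $\mu$, then $|\hat\mu|^2\lesssim|\hat\mu|^2*|\hat\chi|$. Therefore
\[
\int|\hat\mu|^2d\Lambda\ \lesssim\ R^{m-1-\tau}\int|\hat\mu(\zeta)|^2(1+|\zeta|/R)^{-2d}\,d\zeta\ \lesssim\ R^{m-1-\tau}R^{d-s},
\]
by the standard bound $\int_{|\zeta|\leq T}|\hat\mu|^2\lesssim T^{d-s}$; see \cite[Section 3.8]{MattilaF}.
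\end{proof}

\begin{prop}\label{boot}
Let $\mu$ be a probability measure on a compact set $K\subset\{x_d>0\}$ with $\mu(B(x,\rho))\lesssim\rho^s$ for some $s>m$. Suppose that there are $r\in(0,1)$, matrices $D_n$ with $\|D_n^{\pm1}\|\lesssim1$, and successively finer finite partitions $\mathcal P_n$ of $K$ such that each $Q\in\mathcal P_n$, with the normalised restriction $\mu_Q$, is a translate of $r^nD_nK$, with the measure $(r^nD_n)\mu$.

Let $h\colon\{x_d>0\}\to\R^m$ be a smooth map with $Dh(x)=c(x)L_{g(x)}T$, where $c$ is positive and continuous and $T$ is a fixed invertible matrix. Then $h(K)$ has positive Lebesgue measure.
\end{prop}

\begin{proof}
Let $\nu=g\mu$. Call $\tau\geq0$ \emph{admissible} if there is a compact set $\Theta$ with $\nu(\Theta)>0$ and
\begin{equation}\label{adm}
\nu(B(\theta,\rho))\ \lesssim\ \rho^\tau\qquad(\theta\in\Theta,\ \rho>0).
\end{equation}
Given a compact set $\Theta$, let $K_n$ be the union of those $Q\in\mathcal P_n$ which meet $g^{-1}\Theta$, and let $\nu_n=g(\mu|_{K_n})$. The sets $K_n$ decrease to $K\cap g^{-1}\Theta$, and $\nu_n$ is supported within $O(r^n)$ of $\Theta$. For a measure $\sigma$ on $\R^m$ let $\|\sigma\|_n^2=\sum_J\sigma(J)^2$, summed over the grid cubes $J$ of side $r^n$.

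\emph{Step 1: every $\tau<m$ is admissible.} Clearly $0$ is admissible. As $s>m$, it suffices to show that if $\tau$ is admissible and
\[
0\ <\ \tau''\ <\ \tau'\ <\ \min\{m,\tau+s-m\},
\]
then so is $\tau''$. Recall that $\|\sigma\|_n^2\lesssim r^{nm}\int_{|\xi|\leq r^{-n}}|\hat\sigma|^2$. Summing Lemma \ref{fourier}, applied to $D_n\mu$ and $\nu|_\Theta$, over dyadic $R$ gives
\[
\sum_nr^{-n\tau'}\int_\Theta\|L_\theta D_n\mu\|_n^2\,d\nu(\theta)\ <\ \infty.
\]
Replacing $\Theta$ by a compact subset of positive measure, we may thus assume that
\begin{equation}\label{good}
\|L_\theta D_n\mu\|_n^2\ \lesssim\ r^{n\tau'}\qquad(\theta\in\Theta,\ n\geq1).
\end{equation}

For each $Q\in\mathcal P_n$ contained in $K_n$, choose $x\in Q$ with $\theta_Q=g(x)\in\Theta$. On $Q$ we have $g(y)=\theta_Q+x_d^{-1}L_{\theta_Q}(y-x)+O(r^{2n})$, so \eqref{good} gives $\|g\mu_Q\|_{2n}^2\lesssim r^{n\tau'}$. Group the sets $Q$ according to the grid cube $J$ of side $r^n$ which contains $\theta_Q$. The image of a group lies in a fixed dilate $CJ$, so its mass is at most $\nu_n(CJ)$, and the images of different groups have bounded overlap. Using the triangle inequality within each group,
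\[
\|\nu_{2n}\|_{2n}^2\ \leq\ \|\nu_n\|_{2n}^2\ \lesssim\ r^{n\tau'}\sum_J\nu_n(CJ)^2\ \lesssim\ r^{n\tau'}\|\nu_n\|_n^2.
\]
Also $\|\nu_{2n+1}\|_{2n+1}\lesssim\|\nu_{2n}\|_{2n}$. Iterating $O(\log n)$ times yields
\[
\|\nu|_\Theta\|_n^2\ \leq\ \|\nu_n\|_n^2\ \lesssim\ n^Cr^{n\tau'}.
\]
Hence $\nu|_\Theta$ has finite $\tau''$-energy, and $\nu(\Theta\cap B(\theta,\rho))\leq C_\theta\rho^{\tau''}$ for $\nu$-almost every $\theta\in\Theta$. By the density theorem for Radon measures, the same kind of bound holds for $\nu(B(\theta,\rho))$. Passing to a compact subset on which the constant is bounded shows that $\tau''$ is admissible.

\emph{Step 2: absolute continuity.} Fix an admissible $\tau>2m-s$, with its set $\Theta$, and let $\sigma_n=h(\mu|_{K_n})$. Let $\varphi$ be a Schwartz function on $\R^m$ such that $\hat\varphi$ has compact support and equals $1$ near $0$, and write $\varphi_\delta=\delta^{-m}\varphi(\cdot/\delta)$. Put $\delta_n=r^{3n/2}$ and $\psi=\varphi_{\delta_1}-\varphi$. Then $\hat\psi$ is supported in an annulus, and $\varphi_{\delta_{n+1}}-\varphi_{\delta_n}=\psi_{\delta_n}$.

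Let $x\in Q\in\mathcal P_n$. Replacing $h$ by its linearisation at $x$ moves the points of $Q$ by $O(r^{2n})$. This changes $h\mu_Q*\psi_{\delta_n}$ by $O(r^{2n}/\delta_n)=O(r^{n/2})$ in $L^1$. After rescaling, we obtain
\[
\|h\mu_Q*\psi_{\delta_n}\|_{L^1}\ \lesssim\ r^{n/2}+\|L_{g(x)}TD_n\mu*\psi_{r^{n/2}/c(x)}\|_{L^1}.
\]
The last function has integral $O(r^{n/2})$ in absolute value outside a fixed ball. By Cauchy--Schwarz on this ball and Plancherel's theorem,
\[
\|h\mu_Q*\psi_{\delta_n}\|_{L^1}\ \lesssim\ r^{n/2}+\Big(\int_{|\xi|\asymp r^{-n/2}}\big|(L_{g(x)}TD_n\mu)^\wedge(\xi)\big|^2\,d\xi\Big)^{1/2}.
\]
Integrate this over $x\in K_n$ with respect to $\mu$. The point $g(x)$ then has distribution $\nu_n$, and \eqref{adm} gives $\nu_n(B(\theta,\rho))\lesssim\rho^\tau$ for all $\theta$ and all $\rho\geq r^n$. By Cauchy--Schwarz and Lemma \ref{fourier},
\[
\|\sigma_n*\psi_{\delta_n}\|_{L^1}\ \lesssim\ r^{n/2}+r^{n(s+\tau-2m)/4},
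\]
which is summable. Since
\[
\|\sigma_{n+1}*\varphi_{\delta_{n+1}}-\sigma_n*\varphi_{\delta_n}\|_{L^1}\ \lesssim\ \mu(K_n\setminus K_{n+1})+\|\sigma_n*\psi_{\delta_n}\|_{L^1},
\]
the functions $\sigma_n*\varphi_{\delta_n}$ converge in $L^1$. Their weak limit is $h(\mu|_{g^{-1}\Theta})$. This non-zero measure on $h(K)$ is therefore absolutely continuous.
\end{proof}

To prove part (i) of the theorem, translate so that $a=0$. By Lemma \ref{subsystem} we may assume that $K$ is strongly separated and homogeneous, with linear part $rO$ and dimension $s>m$. Passing to a small cylinder and rotating, we may assume that $K\subset\{x_d>0\}$. Apply Proposition \ref{boot} to the natural measure, with $D_n=O^n$ and $h=g$. As $g$ is $P_0$ followed by a chart of the upper hemisphere, (i) follows.

For (ii) we may likewise assume that $A$ and $B$ are strongly separated and homogeneous, with positive linear parts $r$ and $r'$. After passing to cylinders and reflecting, they lie in $(0,\infty)$. Let $n'$ be the least integer with $(r')^{n'}\leq r^n$, and let $\mathcal P_n$ consist of the products of cylinders of levels $n$ and $n'$. The product of the natural measures on $K=A\times B$ satisfies the hypotheses of Proposition \ref{boot} with $D_n=\operatorname{diag}(1,(r')^{n'}/r^n)$. For the quotient take $h=g$. For the product take $h(x)=x_1x_2$, for which $Dh(x)=x_2L_{g(x)}\operatorname{diag}(1,-1)$. \hfill\qed

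\subsection{Proof of Theorem \ref{threshold}}

Let $K=F-F$. If $F$ lies in a $k$-plane, then $\hd K\leq k$ and almost every $\pi$ is injective on that plane, so $\Sigma_k(F)$ is null. We exclude this case from now on, and begin with two reductions.

First, $\Sigma_k(F)$ has positive measure provided that
\begin{equation}\label{contains}
K\text{ contains a self-similar set }K_0\text{, generated by homotheties, with }\hd K_0>k.
\end{equation}
Indeed, for almost every $\pi_1\in G(k+1,d)$ the set $\pi_1K_0$ is a self-similar set of the same kind, of dimension greater than $k$ by the Marstrand--Mattila theorem. By Theorem \ref{visible}(i), a positive proportion of the lines in $\pi_1$ through the origin meet $\pi_1K_0\setminus\{0\}$. The orthogonal complement in $\pi_1$ of such a line is a $k$-plane whose projection is not injective on $F$. Now integrate over $\pi_1$.

Secondly, by strong separation there is $c>0$ such that every non-zero element of $K$ is a multiple of an element of $\G K'$, where $K'=\{y\in K:|y|\geq c\}$. Since $\G$ is finite and $K'$ is compact, $\Sigma_k(F)$ is null provided that
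\begin{equation}\label{miss}
0\notin\pi K'\text{ for almost every linear map }\pi\colon\R^d\to\R^k.
\end{equation}
For $E\subseteq K'$, the maps with $\|\pi\|\leq1$ and $0\in\pi E$ have outer measure $O((\operatorname{diam}E)^k)$. So $\HH^k$-null subsets of $K'$ may be ignored in \eqref{miss}.

\emph{Commensurable ratios.} Here Lemma \ref{match}(iii), with $\eta$ small, gives $A_w=A_{w'}=r_wI$. Then $S_wF-S_{w'}F$ is a translate of $r_wK$. Thus every ball $B(y,2\rho)$ with $y\in K$ contains a \emph{copy} $\lambda K+b\subseteq K$, where $\lambda\asymp\rho$ takes boundedly many values for each $\rho$. A $5\rho$-separated subset of $K$ with $N$ points therefore gives $\gtrsim N$ disjoint copies with a common ratio $\lambda\asymp\rho$, and these generate a self-similar subset of $K$. If $\hd K>k$, this proves \eqref{contains}. If $\hd K\leq k$, it forces $N\lesssim\rho^{-k}$, so that $\HH^k(K)<\infty$.

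It remains to prove \eqref{miss} when $0<\HH^k(K)<\infty$. For this we follow the idea of Simon and Solomyak \cite{SS}. The set $K$ is purely $k$-unrectifiable. Otherwise it would have an approximate tangent $k$-plane at some point \cite[Theorems 6.2 and 15.19]{Mattila}, and rescaling the copies in small balls around that point would show that $\HH^k|_K$ is carried by a $k$-plane. This is impossible, because that measure has support $K$. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mattila}, $\pi K$ is Lebesgue null for almost every $\pi$.

Let $\Pi$ be a compact set of such maps and let $\eps>0$. By compactness there is $\eta>0$ such that the $\eta$-neighbourhood of $\pi K$ has measure less than $\eps$ for all $\pi\in\Pi$. Consider a small copy $\lambda K+b$ which meets $K'$, so that $|b|\asymp1$. Suppose that $\pi_1,\pi_2\in\Pi$ agree on $b^\perp$ and that each vanishes somewhere on this copy. Then $\|\pi_1-\pi_2\|\lesssim\lambda$, so $-\pi_2b/\lambda$ lies within $O(\lambda)$ of $\pi_1K$. By Fubini's theorem in the variables $(\pi|_{b^\perp},\pi b)$, the maps in $\Pi$ which vanish somewhere on the copy have measure $O(\eps\lambda^k)$, once $\lambda$ is small enough.

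At $\HH^k$-almost every $y\in K$ we have $\HH^k(K\cap B(y,2\rho))\lesssim\rho^k$ for all small $\rho$, so a copy takes up a fixed proportion of such a ball. Repeated use of the Vitali covering theorem therefore covers almost all of $K$ by disjoint, arbitrarily small copies. Their ratios satisfy $\sum_i\lambda_i^k=1$. Hence $\{\pi\in\Pi:0\in\pi K'\}$ has measure $O(\eps)$, and \eqref{miss} follows.

\emph{Incommensurable ratios in the plane.} Let $s=\hd F$, so that $\hd K\leq2s$. It suffices to prove that $\HH^1(K)=0$ if $s\leq1/2$, and that \eqref{contains} holds if $s>1/2$.

The case $s<1/2$ is clear, so let $s=1/2$; compare \cite{Eroglu}. Let $\mu$ be the measure with $\mu(S_wF)=r_w^{1/2}$. Given $N$, Lemma \ref{match}(ii) provides words $a_1,\dots,a_N$ with disjoint cylinders and a common linear part $\lambda I$, where $\lambda<1/2$. Given $u,u'\in\W(\rho)$, let $w,w'$ be as in Lemma \ref{match}(iii) with $\eta=\lambda$, and consider
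\[
\bigcup_{j=1}^NS_{wa_j}F\times S_{w'a_j}F\ \subseteq\ S_uF\times S_{u'}F.
\]
The set on the left has $\mu\times\mu$-measure at least $N\lambda r_w/2$, and its image under $(x,y)\mapsto x-y$ has diameter at most $4\lambda r_w$. It takes up at least a proportion $c(N)>0$ of the set on the right. What remains is a finite union of products of cylinders from $\W(\rho')$ for some smaller $\rho'$, so the construction can be repeated until the remainder has arbitrarily small measure. The image of each remaining product has diameter at most a constant times its measure. Hence the Hausdorff content of $K$ satisfies $\HH^1_\infty(K)\lesssim1/N$, and $\HH^1(K)=0$.

Now let $s>1/2$. There is a strongly separated homogeneous self-similar set $F'\subseteq F$, generated by homotheties, which has dimension $s'>1/2$ and is not contained in a line. To obtain it, take a high iterate of the system in Lemma \ref{subsystem}, of order divisible by $\#\G$. Then prefix its words by three fixed words which have a common linear part $\lambda I$ and whose cylinders are disjoint and not all met by one line.

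Let $\mu$ be the natural measure on $F'$. Every sufficiently thin strip misses some cylinder of a fixed level. Iterating this, strips of width $\delta$ have measure $O(\delta^\gamma)$ for some $\gamma\in(0,2s'-1)$. By self-similarity, $\delta\times\ell$ rectangles with $\delta\leq\ell$ have measure $O(\ell^{s'}(\delta/\ell)^\gamma)$. Let $X$ and $Y$ be independent, each distributed as the difference of two independent $\mu$-random points. Suppose that $|X-tY|\leq\delta$ with $t\in[1,2]$, and that $\max\{|Y|,\delta\}\asymp\ell$. Given $Y$, the point $X$ lies in an $O(\delta)\times O(\ell)$ rectangle. Given both, $t$ lies in a set of length $O(\delta/\ell)$. Summing over dyadic $\ell$,
\[
\int_1^2\mathbb P(|X-tY|\leq\delta)\,dt\ \lesssim\ \sum_{\delta\leq\ell\leq1}\ell^{2s'}(\delta/\ell)^{1+\gamma}\ \lesssim\ \delta^{1+\gamma}.
\]
So for almost every $t\in[1,2]$ the set $F'-tF'$ carries a measure of finite $(1+\gamma/2)$-energy.

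This set is generated by homotheties which depend continuously on $t$. The condition $\hd(F'-tF')>1$ is open in $t$, by Lemma \ref{subsystem} and the stability of disjointness. Since the ratios are incommensurable and $\G$ is finite, the quotients $r_{w'}/r_w$ with $O_w=O_{w'}=I$ are dense in $(0,\infty)$. Hence $K_0=S_wF'-S_{w'}F'$ satisfies \eqref{contains} for some such pair. \hfill\qed

\section{Final remarks}

Theorems \ref{every} and \ref{typical} hold for all self-similar sets, and Theorem \ref{threshold} with Corollary \ref{transitive} decides whether $\Sigma_1(F)$ is null for every strongly separated set in the plane. For example, for the Sierpi\'nski triangle with ratio $\lambda<1/3$ the difference set is strongly separated with seven maps. The value $1$ therefore occurs with positive probability precisely when $\lambda>1/7$, that is, when the dimension exceeds $\log_73$.

For $d\geq3$ we have not determined when $\Sigma_k(F)$ is null if $\G$ is finite and the ratios are incommensurable, or if $\G$ is infinite and does not act transitively. A related question is whether the assumption on $\G$ can be removed from Theorem \ref{visible}(i). It is used only in Lemma \ref{subsystem}, to ensure that all cylinders of one level have the same orientation. Finally, Proposition \ref{boot} produces a density in $L^1$, and the argument does not show that the sets in Theorem \ref{visible} have non-empty interior.

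\end{document}
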